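\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{\scshape First-order convergence of tree methods for\\ multi-asset American options with kinked payoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $n$-step multinomial trees approximate Brownian optimal stopping problems with error $O(1/n)$, in every dimension, when the payoff is the maximum of finitely many smooth functions that cross transversally. This order is optimal. The result covers American basket, spread, max-call and min-put options on any number of assets, and assumes nothing about the exercise boundary. For suprema of infinite families, and in particular for all convex Lipschitz payoffs, the error is $O(\log n/n)$. A convex payoff on two assets shows that $O(1/n)$ can fail for infinite families. The main tool is a new Dini estimate for the contact set of the parabolic obstacle problem, which is uniform over regular, singular and degenerate points.
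\end{abstract}

\section{Introduction}

The subject of this paper is the discretization of the parabolic obstacle problem
\begin{equation}\label{eq:obstacle}
\begin{cases}
\max\left\{-v_t+\tfrac12\tr(\Sigma D^2v)+b\cdot Dv-rv,\ g-v\right\}=0&\text{on }(0,T]\times\R^d,\\
v(0,\cdot)=g,
\end{cases}
\end{equation}
where $\Sigma$ is positive definite, $b\in\R^d$, $r\in\R$, and $t$ is the time to maturity. If $X$ is a Brownian motion with drift $b$ and covariance $\Sigma$ started at $x$, then $v(T,x)$ equals
\[
V(x)=\sup_{\sigma\le T}\E\left[e^{-r\sigma}g(X_\sigma)\right],
\]
the supremum being over stopping times. This is the Black--Scholes price of an American option on $d$ assets with log-prices $x$. A \emph{tree method} sets $\tau=T/n$, replaces $X$ by a lattice walk $x+S_k$ with independent steps distributed as some $Y$, and computes
\[
V_n(x)=\max_{\sigma\le n}\E\left[e^{-r\tau\sigma}g(x+S_\sigma)\right]
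\]
by backward induction. The method is due to \citet{CRR} for one asset and to \citet{BEG} for several. Convergence is known \citep{AK}. The question we address is its order when $d\ge2$.

Taylor's formula suggests the order $1/n$, but that computation needs four bounded derivatives, and they are missing for two reasons. First, traded payoffs are maxima of several functions and have kinks. Second, $D^2v$ jumps across the exercise boundary. For the put on one asset that boundary is a smooth curve whose behavior near maturity is known. In higher dimensions, free boundaries of obstacle problems can have singular points \citep{Caf,CPS,MR}, and they can approach a whole hypersurface of kinks as $t\to0$.

Theorem~\ref{thm:main} shows that the error is nevertheless $O(1/n)$, in every dimension, when $g$ is the maximum of finitely many smooth functions that cross transversally. It also gives $O(\log n/n)$ when $g$ is the supremum of any family with a common lower Hessian bound. Theorem~\ref{thm:counter} shows that the two cases really differ: for $d=2$ there is a $C^{1,1}$ payoff, convex in the asset prices, such that $n(V_n-V)\to+\infty$ at some point.

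Rates close to $1/n$ have been published for one asset. European prices converge at rate $1/n$ \citep{Walsh}. For the American put, \citet{L98,L02,L20} obtained successively better bounds, the last being $O((\log n)^\alpha/n)$ with $\alpha$ between $1$ and $3/2$, depending on the dividend yield and the sign of the error. That proof uses the smoothness of the exercise curve and its asymptotics at maturity. With several assets the known rates are much slower. \citet{Jak} and \citet{Sis} treat finite difference schemes with variable coefficients; the latter obtains order $1/4$ in the time step and $1/2$ in the space step. \citet{Dol} treats multinomial trees, with jumps allowed, by strong approximation. We know of no earlier bound better than $n^{-1/2}$ for multi-asset American options. Theorem~\ref{thm:main} reaches the optimal order for constant coefficients, and contains the one-asset put as a special case. Bounds that are optimal up to a logarithm or an arbitrarily small power are classical in a different setting, namely finite elements for elliptic problems with smooth obstacles \citep{Bai,Nit}.

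Our starting point is an idea of \citet{DS}. When the obstacle is a supremum of regular functions, the solution satisfies an equation without obstacle whose source is controlled by the individual functions, and the kinks lie in the continuation region. Related statements appear in \citet{LS}, \citet{JLL}, \citet{BD} and \citet{Vil}. We prove the version we need directly and use it twice. The bounded source, fed into the tree, produces a discrete function that nearly solves the discrete obstacle problem. A quantitative form of the absence of stopping at kinks then shows that the large errors created by the kinks do not affect the exercise decision. These two steps give $\log n/n$.

The logarithm comes from a singular integral of the source with an even kernel. Such integrals are bounded on indicators of smooth domains \citep{MOV}. Theorem~\ref{thm:dini} shows that they are also bounded on contact sets, whatever their singularities. Its proof uses the energy of \citet{Weiss}, the classification of homogeneous solutions of \citet{CPS}, and an improvement of flatness in the manner of \citet{DeS}. It also uses a variance identity related to the monotonicity formulas of \citet{Mon}, \citet{Bla} and \citet{LM}. The idea of following the density of the contact set from scale to scale appears in \citet{ALS}.

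\subsection{Outline of the Paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} states the assumptions and results, and Section~\ref{sec:app} applies them to options on several assets. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}: Sections~\ref{sec:source} and \ref{sec:walk} contain the estimates on the value function and on the walk, Section~\ref{sec:dini} contains the estimate on the contact set, and Section~\ref{sec:end} combines them. Section~\ref{sec:counter} proves Theorem~\ref{thm:counter}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item $\tau=T/n$, $h=\sqrt\tau$, $t_k=k\tau$, and $\Pi\phi(x)=\E\phi(x+Y)$. We always take $n\ge2$.
\item $H=\Delta-\partial_t$, $\Gamma_t(y)=(4\pi t)^{-d/2}e^{-|y|^2/4t}$, and $P_t\phi=\Gamma_t*\phi$.
\item For $z=(t,x)$ we put $|z|=\max\{|t|^{1/2},|x|\}$. We write $Q_r=(-r^2,0]\times B_r$, $Q_r(z)=z+Q_r$, and $v_r(t,x)=r^{-2}v(r^2t,rx)$.
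\item $W^{1,2,p}$ is the space of functions with one time derivative and two space derivatives in $L^p$.
\item $C$ and $c$ are positive constants that do not depend on $n$ or $x$. The symbol $\omega=\omega(x)$ stands for a function $Ce^{C|x|}$. All three may change from line to line.
\end{itemize}

\subsection{Solution concepts and definitions}

\begin{definition}
A \emph{solution with right-hand side $f$} in $Q_1$ is a bounded continuous function $v\ge0$ that belongs to $W^{1,2,p}(Q_r)$ for all $r<1$ and $p<\infty$ and satisfies $Hv=f\1_{\{v>0\}}$ a.e. Its \emph{contact set} is $\{v=0\}$. The \emph{half-space solutions} are $p_{e,b}(x)=\frac12(x\cdot e+b)_+^2$, with $|e|=1$ and $b\in\R$.
\end{definition}

We use freely the interior estimates and the Harnack inequality for $H$ \citep{Lie}, the fact that the derivatives of a $W^{1,2,p}$ function vanish a.e.\ on its zero set, and the dynamic programming principle for optimal stopping \citep{PS}. From free boundary theory we need one result, Lemma~6.3 of \citet{CPS}.

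\begin{lemma}\label{lem:cps}
Let $v\ge0$ solve $Hv=\1_{\{v>0\}}$ in $(-\infty,0]\times\R^d$, with $v\le C(1+|z|^2)$ and $v_r=v$ for all $r>0$. Then $v=0$, or $v=p_{e,0}$ for some $e$, or $v$ is a polynomial with $Hv=1$.
\end{lemma}

\section{Main Results}\label{sec:main}

Throughout, $K$ is a fixed constant. The first assumption concerns the payoff.

\begin{assumption}\label{as:sup}
$g=\sup_{a\in A}g^a$, where $g^a\in C^2(\R^d)$, $D^2g^a\ge-Ke^{K|x|}I$ for all $a$, and $|g|\le Ke^{K|x|}$.
\end{assumption}
The set $A$ is arbitrary. Exponential growth is allowed because $x$ is a vector of log-prices. The next two assumptions concern the step $Y$, whose law depends on $n$.

\begin{assumption}\label{as:mom}
$|Y|\le K\sqrt\tau$ and $\left|\E Y-b\tau\right|+\left|\E Y^{\otimes2}-\Sigma\tau\right|+\left|\E Y^{\otimes3}\right|\le K\tau^2$.
\end{assumption}
This is the usual condition for first-order consistency on smooth functions.

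\begin{assumption}\label{as:lattice}
$Y=y_0+\sqrt\tau L\xi$, where $y_0\in\R^d$, $L$ is a matrix with $\|L\|,\|L^{-1}\|\le K$, and $\xi$ is a $\mathbb Z^d$-valued variable that takes each of the values $0,e_1,\dots,e_d$ with probability at least $1/K$.
\end{assumption}
This says that the tree recombines. Both $y_0$ and $L$ may depend on $n$. The last assumption is needed only for the rate $1/n$.

\begin{assumption}\label{as:finite}
$A$ is finite, each $g^a$ is $C^3$ with derivatives of order $0,\dots,3$ bounded by $Ke^{K|x|}$, and
\[
|g^a-g^{a'}|+|Dg^a-Dg^{a'}|\ge K^{-1}e^{-K|x|}\qquad\text{for }a\ne a'.
\]
\end{assumption}
The inequality rules out tangency between two pieces. Any number of pieces may meet at a point, and no sign condition is placed on the generator applied to $g^a$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let Assumptions~\ref{as:sup}--\ref{as:lattice} hold. There is $C=C(d,T,K,\Sigma,b,r)$ such that, for all $x\in\R^d$,
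\begin{equation}\label{eq:log}
|V_n(x)-V(x)|\le Ce^{C|x|}\,\frac{\log n}{n}.
\end{equation}
If Assumption~\ref{as:finite} also holds, then
\begin{equation}\label{eq:sharp}
|V_n(x)-V(x)|\le \frac{Ce^{C|x|}}{n}.
\end{equation}
\end{theorem}

\begin{remark}
The order in \eqref{eq:sharp} is optimal for every $d$. Take $r=0$, $b=0$, $\Sigma=I$, $g=\max\{x_1,-x_1\}$, and let $Y/\sqrt\tau$ consist of independent fair signs. Waiting until maturity is optimal, so Stirling's formula gives $V_n(0)=V(0)\left(1-\frac1{4n}+O(n^{-2})\right)$ for even $n$.
\end{remark}

Assumption~\ref{as:finite} cannot simply be dropped.

\begin{theorem}\label{thm:counter}
Let $d=2$, $T=1$, $r=0$, $b=0$, $\Sigma=2I$, and let $Y/\sqrt{2\tau}$ consist of two independent fair signs. There are a point $x_0$ and a function $g$ with bounded first and second derivatives such that
\[
\lim_{n\to\infty}n\left(V_n(x_0)-V(x_0)\right)=+\infty .
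\]
Moreover, $g$ can be chosen to be a convex function of $(e^{x_1},e^{x_2})$.
\end{theorem}

This $g$ is a supremum of paraboloids with a common Hessian, so Assumptions~\ref{as:sup}--\ref{as:lattice} hold. We do not claim that the factor $\log n$ in \eqref{eq:log} is the smallest possible one.

\section{Application: American Options on Several Assets}\label{sec:app}

Consider $d$ assets with prices $s_i=e^{x_i}$, volatilities $\sigma_i>0$, dividend yields $\delta_i$, and a nonsingular correlation matrix $(\rho_{ij})$. Then $\Sigma_{ij}=\rho_{ij}\sigma_i\sigma_j$ and $b_i=r-\delta_i-\sigma_i^2/2$. Two standard trees are built from a random vector $\epsilon\in\{-1,1\}^d$. The \emph{decoupled tree} takes $\epsilon$ uniform and $Y=b\tau+\sqrt\tau\,\Sigma^{1/2}\epsilon$. The \emph{Boyle--Evnine--Gibbs tree} takes $Y_i=\sigma_i\sqrt\tau\,\epsilon_i$ and gives $\epsilon$ the probability
\[
2^{-d}\Big(1+\sum_{i<j}\rho_{ij}\epsilon_i\epsilon_j+\sqrt\tau\sum_i\frac{b_i}{\sigma_i}\epsilon_i\Big).
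\]
For the second tree we assume that $1+\sum_{i<j}\rho_{ij}\epsilon_i\epsilon_j>0$ for all $\epsilon$, which is automatic for $d\le2$, and that $n$ is large.

\begin{proposition}
For either tree, the American option with a convex Lipschitz payoff $\varphi(s)$ is priced with error $O(\log n/n)$. If $\varphi$ is the maximum of finitely many affine functions, the error is $O(1/n)$. Both bounds are locally uniform in $s\in(0,\infty)^d$.
\end{proposition}

\begin{proof}
Assumption~\ref{as:lattice} holds with $\xi_i=(1+\epsilon_i)/2$. Assumption~\ref{as:mom} is immediate for the decoupled tree. For the other, $\E\epsilon_i=\sqrt\tau b_i/\sigma_i$ and $\E\epsilon_i\epsilon_j=\rho_{ij}$, while $\E\epsilon_i\epsilon_j\epsilon_k$ is zero for distinct indices and is a first moment otherwise.

Writing $\varphi$ as the supremum of its supporting affine functions gives $g^a=\alpha^a_0+\sum_i\alpha_i^ae^{x_i}$ with $\alpha^a_1,\dots,\alpha^a_d$ bounded. So Assumption~\ref{as:sup} holds. In the finite case take the pieces distinct. The difference of two of them is either a nonzero constant or has a partial derivative $\gamma e^{x_i}$ with $\gamma\neq0$. This gives Assumption~\ref{as:finite}.
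\end{proof}

The rate $1/n$ therefore holds for basket calls and puts, spread and exchange options, calls on the maximum, puts on the minimum, and straddles and strangles on baskets, for all interest rates and dividend yields.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first reduce to the heat equation. A linear change of variables makes $\Sigma=2I$. Put $\tilde g=e^{b\cdot x/2}g$ and $\kappa=r+|b|^2/4$. By Girsanov's theorem, $e^{b\cdot x/2}V$ is the value of the problem with zero drift, discount rate $\kappa$ and payoff $\tilde g$.

In the tree, tilt the law of $Y$ by $e^{-b\cdot Y/2}$. Assumption~\ref{as:mom} and Taylor's formula give $\E e^{-b\cdot Y/2}=e^{-|b|^2\tau/4}(1+O(\tau^2))$. They also show that the tilted law satisfies Assumptions~\ref{as:mom} and \ref{as:lattice} with zero drift and a larger $K$. Hence $e^{b\cdot x/2}V_n$ is the value of the tilted tree with payoff $\tilde g$ and discount rate $\kappa+O(\tau)$. Replacing this rate by $\kappa$ costs at most $C\tau\E\max_{k\le n}|\tilde g(x+S_k)|\le\omega\tau$.

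Assumption~\ref{as:finite} is preserved by these changes. So is the following consequence of Assumption~\ref{as:sup}, which is all that we use: $|g|+|Dg|\le\omega$, and $D^2g\ge-\omega I$ in the sense of distributions. We drop the tildes and fix $\Phi=C\exp(C\sqrt{1+|x|^2})$ with $C$ so large that
\[
\psi=g+\Phi\quad\text{is convex}.
\]
Under Assumption~\ref{as:finite} we also require each $g^a+\Phi$ to be convex.

From now on $X$ has generator $\Delta$, and the letters $r$ and $b$ are free for other uses. Set $G(t,x)=e^{\kappa t}g(x)$ and
\[
u(t,x)=\sup_{\sigma\le t}\E\, G(t-\sigma,X_\sigma),\qquad U_n(x)=\max_{\sigma\le n}\E\, G(t_{n-\sigma},x+S_\sigma).
\]
It suffices to estimate $U_n-u(T,\cdot)$. We consider $u$ for $t\le2T$. It is continuous, satisfies $|u-g|\le\omega\sqrt t$, and solves $Hu=0$ outside the contact set $\mathcal S=\{u=G\}$. Since $e^{-\kappa t}u$ is nondecreasing in $t$,
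\begin{equation}\label{eq:monotone}
(t,x)\in\mathcal S\ \text{ and }\ 0\le s\le t\quad\Longrightarrow\quad(s,x)\in\mathcal S .
\end{equation}

\subsection{The source term and the kinks}\label{sec:source}

\begin{lemma}\label{lem:source}
The distribution $\mu=-Hu$ is a function with $0\le\mu\le\omega\1_{\mathcal S}$. Consequently $u\in W^{1,2,p}_{loc}$ in $\{t>0\}$ for all $p<\infty$, and
\begin{equation}\label{eq:duhamel}
u(t,\cdot)=P_tg+\int_0^tP_{t-s}\mu(s,\cdot)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Since $P_s\psi\ge\psi$ and $P_s\Phi\le\Phi+\omega s$, we have $g\le P_sg+\omega s$. Hence
\[
G(t+s,\cdot)\le P_sG(t,\cdot)+\omega s\le P_su(t,\cdot)+\omega s.
\]
Insert this, with $s=\delta-\sigma$, in
\[
u(t+\delta,x)=\sup_{\sigma\le\delta}\E\left[G(t+\delta-\sigma,X_\sigma)\1_{\{\sigma<\delta\}}+u(t,X_\delta)\1_{\{\sigma=\delta\}}\right].
\]
The strong Markov property gives $0\le u(t+\delta,\cdot)-P_\delta u(t,\cdot)\le\omega\delta$. Dividing by $\delta$ and letting $\delta\to0$ gives $0\le\mu\le\omega$, and $\mu$ vanishes off $\mathcal S$. The rest follows from interior estimates and from uniqueness for the heat equation under exponential growth.
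\end{proof}

We measure the kinks seen from $x$ at distance $\sqrt t$ by
\[
m(t,x)=\frac{P_t\psi(x)-\psi(x)}{t}=\frac1tP_t(\psi-\ell_x)(x),
\]
where $\ell_x$ is any affine function supporting $\psi$ at $x$. Note that $\psi-\ell_x\ge0$, that $t\,m(t,x)$ is nondecreasing in $t$, and that $m\le\omega/\sqrt t$ for bounded $t$. At a kink, $m$ is of order $t^{-1/2}$. Part (i) of the next lemma is therefore a quantitative statement that one does not stop there.

\begin{lemma}\label{lem:kinks}
Fix $\Lambda\ge2$ and put $\eps=1/(4\Lambda)$. Then:
\begin{enumerate}
\item[(i)] $m(t,x)\le\omega+(u-G)(t,x)/t$ for $t\le T$;
\item[(ii)] $m(t,x)\le C_R\,m(2t,y)$ whenever $|x-y|\le R\sqrt t$;
\item[(iii)] $m(2\Lambda t,x)\le C\,m(t,x)^{\eps}\,m(4\Lambda t,x)^{1-\eps}$;
\item[(iv)] $m^*=\sup_{t\le8\Lambda T}m(t,\cdot)$ satisfies $\int_{B_1(x)}(m^*)^{1-\eps}\le\omega(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
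(i) We have $u\ge P_tg=g+tm-(P_t\Phi-\Phi)\ge G+tm-\omega t$.

(ii) We have $t\,m(t,x)\le P_t(\psi-\ell_y)(x)$ and $\Gamma_t(\cdot-x)\le C_R\Gamma_{2t}(\cdot-y)$.

(iii) Use $\Gamma_{2\Lambda t}\le C\,\Gamma_t^{\eps}\,\Gamma_{4\Lambda t}^{1-\eps}$ and H\"older's inequality for the measure $(\psi-\ell_x)(x+y)\,dy$.

(iv) The measure $\Delta\psi$ is nonnegative and gives mass at most $\omega(x)$ to $B_2(x)$. Also $m(t,\cdot)=t^{-1}\int_0^tP_s(\Delta\psi)\,ds$. So, on $B_1(x)$, $m^*$ is at most $\omega(x)$ plus a multiple of the Hardy--Littlewood maximal function of $\1_{B_2(x)}\Delta\psi$. The weak $(1,1)$ inequality gives $|\{m^*>\lambda\}\cap B_1(x)|\le\omega(x)/\lambda$, and (iv) follows.
\end{proof}

\subsection{Estimates for the walk}\label{sec:walk}

Let $\eta$ be the image under $L$ of the sum of four independent uniform variables on $[-\frac12,\frac12]^d$, independent of the walk. Let $q_k$ be the density of $S_k+h\eta$. The next lemma is an Edgeworth expansion. What matters for us is that its leading correction is even.

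\begin{lemma}\label{lem:llt}
There is $\Lambda\ge2$ such that, for $1\le k\le n$ and $\max\{\tau,t_k-2\tau\}\le t\le t_k$, we can write $q_k=\Gamma_t+E+R$, where $E$ is even, $\int E=0$, and
\[
|E|\le Ck^{-1}\Gamma_{\Lambda t},\qquad|R|\le C\left(k^{-5/4}+(kn)^{-1/2}\right)\Gamma_{\Lambda t}.
\]
In particular, $|q_k-\Gamma_t|\le Ck^{-1}\Gamma_{\Lambda t}$ and $q_k\le C\Gamma_{\Lambda t}$.
\end{lemma}

\begin{proof}
Let $p$ be the density of $(S_k+h\eta)/\sqrt{t_k}$, and let $\lambda=t/t_k\in[\frac13,1]$. Since $\eta$ is bounded and has a bounded density, Hoeffding's inequality gives
\begin{equation}\label{eq:hoeff}
p(y)\le Ck^{d/2}e^{-c|y|^2}.
\end{equation}
This proves the lemma for bounded $k$, with $E=0$. So let $k$ be large.

We have $\hat p(\zeta)=\phi(\zeta/\sqrt k)^k\phi_\eta(\zeta/\sqrt k)$, where $\phi$ and $\phi_\eta$ are the characteristic functions of $Y/h$ and $\eta$. Divide $\R^d$ into the cells $\{\theta:L^\top\theta\in2\pi j+[-\pi,\pi]^d\}$, $j\in\mathbb Z^d$, with centers $\theta_j$. Assumption~\ref{as:lattice} gives $1-|\phi(\theta)|^2\ge K^{-2}\sum_i(1-\cos(L^\top\theta)_i)$. Hence $|\phi(\theta)|\le e^{-c|\theta-\theta_j|^2}$ on cell $j$. If $j\ne0$, then on that cell
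\[
|\phi_\eta(\theta)|=\prod_i\left|\frac{\sin((L^\top\theta)_i/2)}{(L^\top\theta)_i/2}\right|^4\le C|\theta-\theta_j|^4\prod_i(1+|j_i|)^{-4}.
\]
It follows that $\int_{|\zeta|\ge k^{1/10}}|\hat p|\le Ck^{-2}$.

By Assumption~\ref{as:mom}, the first four cumulants of $Y/h$ are $O(h^3)$, $2I+O(h^2)$, $O(h)$ and $O(1)$. Also $kh^2\le T$, $\lambda=1+O(1/k)$, and $\eta$ is symmetric. For $|\zeta|\le k^{1/10}$, Taylor's formula therefore gives
\[
\hat p(\zeta)=e^{-\lambda|\zeta|^2}\left[1+k^{-1}\pi_0(\zeta)+i(kn)^{-1/2}\pi_1(\zeta)+O\big(k^{-3/2}(1+|\zeta|^{10})\big)\right].
\]
Here $\pi_0$ and $\pi_1$ are real polynomials of degree at most four with bounded coefficients, $\pi_0$ is even with $\pi_0(0)=0$, and $\pi_1$ is odd.

Invert the Fourier transform. The term with $\pi_0$ gives $E$, and the term with $\pi_1$ goes into $R$. What is left is bounded by $Ck^{-3/2}$, and also by $Ck^{d/2}e^{-c|y|^2}$ because of \eqref{eq:hoeff}. The geometric mean of these bounds, with weight $1/(2d+6)$ on the second, is $Ck^{-5/4}e^{-c'|y|^2}$.
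\end{proof}

We fix this $\Lambda$ and the corresponding $\eps$ of Lemma~\ref{lem:kinks}.

\begin{lemma}\label{lem:european}
For $1\le k\le n$, we have $|\Pi^kg-P_{t_k}g|\le C\tau\,m(2\Lambda t_k,\cdot)+\omega\tau$.
\end{lemma}

\begin{proof}
Put $t=t_k$ and $\bar\psi(y)=\E\psi(y+h\eta)\ge\psi(y)$. If $|y'-y|\le Ch$, then
\[
\bar\psi(y)-\psi(y)\le\E(\psi-\ell_{y'})(y+h\eta)\le CP_\tau(\psi-\ell_{y'})(y')=C(P_\tau\psi-\psi)(y').
\]
Take $y=x+S_k$ and $y'=y+h\eta$, and average. Since $q_k\le C\Gamma_{\Lambda t}$ and $P_\tau\psi\ge\psi$,
\[
0\le\Pi^k(\bar\psi-\psi)(x)\le C(P_{\Lambda t+\tau}-P_{\Lambda t})(\psi-\ell_x)(x)\le Ck^{-1}P_{2\Lambda t}(\psi-\ell_x)(x).
\]
The right-hand side is $C\tau\,m(2\Lambda t,x)$. Next,
\[
\Pi^k\bar\psi(x)-P_t\psi(x)=\int(q_k-\Gamma_t)(y)\,(\psi-\ell_x)(x+y)\,dy+D\ell_x\cdot\E S_k .
\]
By Lemma~\ref{lem:llt} and $|\E S_k|\le C\tau$, this is at most $C\tau\,m(2\Lambda t,x)+\omega\tau$ in absolute value. The same argument applies to the convex function $\Phi$, for which the analogue of $m$ is bounded by $\omega$. Subtract the two estimates.
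\end{proof}

\subsection{A Dini estimate for the contact set}\label{sec:dini}

This section is independent of the preceding ones, and its constants depend only on $d$. Let $\nu$ be the scale-invariant measure $|z|^{-d-2}dz$ on $\{t\le0\}$. It satisfies
\begin{equation}\label{eq:nu}
\nu(Q_R\setminus Q_r)\le C\log\frac Rr,\qquad\nu\left(\{|t|<r^2\le|x|^2\}\right)\le C,\qquad\int_{Q_1}|z|\,d\nu\le C .
\end{equation}

\begin{theorem}\label{thm:dini}
Let $M\ge2$, and let $v\le M$ be a solution with right-hand side $f$ in $Q_1$, where $|f|\le1$ and $|f(z)-f(0)|\le|z|$. Suppose that $\mu=f\1_{\{v=0\}}$ is nonnegative a.e., and that $v(t,x)=0$ implies $v(s,x)=0$ for $-1<s<t$. Then there is a step function $\beta:(-1,0)\to[0,2]$ such that
\[
\int_{Q_1}\left|\mu(t,x)+\mu(t,-x)-\beta(t)\right|d\nu\le C\log M .
\]
\end{theorem}

The origin need not be a free boundary point, and $f$ may vanish. We begin with two lemmas.

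\begin{lemma}\label{lem:harnack}
If $0\le w\le M$ and $|Hw|\le F$ in $Q_R$, then, for $r\le R$,
\[
\sup_{Q_r}w\le C\Big(\inf_{Q_r}w+Fr^2+M(r/R)^3\Big).
\]
\end{lemma}

\begin{proof}
Take $R=1$. Let $\mathcal P$ be the space of caloric polynomials $\alpha+\beta\cdot x+x\cdot Nx+2t\tr N$, with $N$ symmetric. Write $w=w_1+w_2$, where $w_1$ is caloric and $w_2$ is a heat potential with $|w_2|\le F$. On $Q_\rho$, the function $w_1$ is within $C(M+F)\rho^3$ of $\mathcal P$.

Let $e(\rho)$ be the distance from $w_2$ to $\mathcal P$ in $L^\infty(Q_\rho)$. The same splitting on $Q_\rho$ gives $e(\theta\rho)\le C\theta^3e(\rho)+CF\rho^2$. Iterating with a small fixed $\theta$ yields $e(\rho)\le CF\rho^2$. After adding a constant, we obtain $P\in\mathcal P$ with
\[
0\le w\le P\le w+C(F\rho^2+M\rho^3)\quad\text{in }Q_\rho.
\]

If an element of $\mathcal P$ is nonnegative on $Q_1$, its values at $t=0$ give $N\ge-\alpha I$, and its values at $x=0$ give $2\tr N\le\alpha$. So $|N|\le C\alpha$, and then $|\beta|\le C\alpha$. By scaling, $\sup_{Q_{c\rho}}P\le4\inf_{Q_{c\rho}}P$. This proves the lemma for $r\le c$. For $r>c$ it is trivial.
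\end{proof}

Let $v$ be a solution with $f\ge\frac12$. If $v(z_0)>0$ and $Q_\rho(z_0)\subset Q_1$, then $\sup_{Q_\rho(z_0)}v\ge c\rho^2$. This is the usual nondegeneracy, obtained by applying the maximum principle to $v-c(|x-x_0|^2+t_0-t)$ in $\{v>0\}$. It has two consequences for small $\delta$. If $v\le\delta$ in $Q_1$, then $v=0$ in $Q_{3/4}$. If $|v-p_{e,b}|\le\delta$ in $Q_1$, then in $Q_{3/4}$
\begin{equation}\label{eq:strip}
v=0\ \text{ where }x\cdot e+b\le-C\sqrt\delta,\qquad v>0\ \text{ where }x\cdot e+b\ge C\sqrt\delta .
\end{equation}

\begin{lemma}\label{lem:flat}
There are $\rho\in(0,\frac1{16}]$, $\delta_0>0$ and $C$ with the following property. Let $\delta\le\delta_0$ and $|b|\le\rho$, and let $v$ be a solution with $|f-1|\le\delta^2$ and $|v-p_{e,b}|\le\delta$ in $Q_1$. Then there are $e'$ and $b'$ with $|v_\rho-p_{e',b'}|\le\delta/2$ in $Q_1$ and $|\rho b'-b|\le C\delta$.
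\end{lemma}

\begin{proof}
We argue by compactness. Take $e=e_d$, and consider solutions $v_j$ with $\delta_j\to0$ and $b_j\to b$. Put $w_j=(v_j-p_{e,b_j})/\delta_j$, so that $|w_j|\le1$. Where $w_j>0$ we have $v_j>0$, and hence $Hw_j\ge-\delta_j$. Where $w_j<0$ we have $p_{e,b_j}>0$, and hence $Hw_j\le\delta_j$. Thus $H|w_j|\ge-\delta_j$ in the weak sense.

By \eqref{eq:strip}, $w_j$ vanishes in $Q_{3/4}\cap\{x_d+b_j\le-C\sqrt{\delta_j}\}$. Comparison in the remaining part of $Q_{3/4}$, with the Lipschitz estimate at its flat boundary, gives
\[
|w_j|\le C\big(x_d+b_j+C\sqrt{\delta_j}\big)_+\quad\text{in }Q_{1/2}.
\]
Also $|Hw_j|\le\delta_j$ in $Q_{3/4}\cap\{x_d+b_j>C\sqrt{\delta_j}\}$. So a subsequence converges uniformly in $Q_{1/2}$ to a continuous $w$, with $|w|\le1$, that vanishes for $x_d+b\le0$ and is caloric for $x_d+b>0$. By odd reflection and Taylor's formula,
\[
|w-(x_d+b)_+(\alpha+\beta\cdot x)|\le C\rho^3\quad\text{in }Q_\rho,
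\]
where $\beta\perp e_d$, $|\alpha|+|\beta|\le C$, and $C$ does not depend on $\rho$.

Let $e'_j$ be the unit vector along $e_d+\delta_j\beta$. Then $|v_j-p_{e_j',\,b_j+\delta_j\alpha}|\le\delta_j(C\rho^3+o(1))$ in $Q_\rho$. If $\rho$ is fixed with $C\rho\le\frac14$, the conclusion holds for large $j$, with $b'=(b_j+\delta_j\alpha)/\rho$. Hence there is no sequence of counterexamples with $\delta_j\to0$.
\end{proof}

We decrease $\delta_0$ so that the two consequences of nondegeneracy apply and $C\sqrt{\delta_0}\le\rho/2$ in \eqref{eq:strip}.

\begin{proof}[Proof of Theorem~\ref{thm:dini}]
Let $\chi=\1_{\{v=0\}}$ and $\chi^e(t,x)=\chi(t,x)+\chi(t,-x)$.

\smallskip\noindent\textbf{Step 1: Normalization.}
Let $f_0=f(0)$. If $f_0\le0$, then $0\le\mu\le|z|$ and $\beta=0$ works. So let $f_0>0$. Since $|\mu-f_0\chi|\le|z|$ and $f_0\log(M/f_0)\le C\log M$, it is enough to find $\beta$ with $\int_{Q_1}|\chi^e-\beta|\,d\nu\le C\log(M/f_0)$.

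Put $r_0=f_0^4/M$. By \eqref{eq:nu}, the set $Q_1\setminus Q_{r_0}$ contributes at most $C\log(M/f_0)$. Apply Lemma~\ref{lem:harnack} with $R=f_0$ and $F=2f_0$, and replace $v$ by $v_{r_0}/f_0$. We may then assume that
\begin{equation}\label{eq:normal}
|f-1|\le\tfrac12|z|,\qquad\sup_{Q_r}v\le C\Big(\inf_{Q_r}v+r^2\Big)\quad\text{for all }r\le1,
\end{equation}
and we must find $\beta$ with $\int_{Q_1}|\chi^e-\beta|\,d\nu\le C$.

For this it suffices to divide $Q_1$ into a bounded number of shells $Q_R\setminus Q_r$, $0\le r<R$, on each of which $\chi^e$ is within $C$ in $L^1(\nu)$ of a constant in $\{0,1,2\}$. Indeed, let $\beta(t)$ be the constant of the shell containing $(t,0)$, and use the second bound in \eqref{eq:nu}. Any shell with $R/r\le C$ has the required property.

Let $r_*=\sqrt{v(0)}$. By \eqref{eq:normal}, $\chi=0$ in $Q_{c\min\{r_*,1\}}$. We may therefore assume that $r_*<\frac14$. Then \eqref{eq:normal} gives
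\begin{equation}\label{eq:growth}
0\le v\le C(r_*^2+|z|^2)\quad\text{in }Q_1 .
\end{equation}

\smallskip\noindent\textbf{Step 2: Two integral bounds.}
Let $\zeta(x)\in[0,1]$ be a smooth cutoff, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. For $s_0=\log4\le s<s_*=-2\log r_*\le\infty$, define
\[
w(s,y)=e^s(\zeta v)(-e^{-s},e^{-s/2}y).
\]
By \eqref{eq:growth}, $0\le w\le C(1+|y|^2)$. With $\mathcal L=\Delta-\frac y2\cdot D$,
\begin{equation}\label{eq:ss}
w_s=\mathcal Lw+w-1+\1_{\{w=0\}}+R,\qquad|R|\le Ce^{-s/2}(1+|y|).
\end{equation}
The bound on $R$ holds because $|H(\zeta v)-\1_{\{\zeta v>0\}}|\le C|z|$, by \eqref{eq:normal} and the interior gradient estimate.

We work in $L^2(\gamma)$, where $\gamma=\Gamma_1(y)\,dy$. The operator $\mathcal L$ is self-adjoint there, and it equals $-j/2$ on Hermite polynomials of degree $j$. Let $w_0$ and $w_1$ be the components of $w$ of degrees $0$ and $1$, and let
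\[
\alpha(s)=\gamma(\{w(s,\cdot)=0\}).
\]

Consider the energy $\mathcal E=\int(\frac12|Dw|^2-\frac12w^2+w)\,d\gamma$. Since $w_s=0$ a.e.\ on $\{w=0\}$, equation \eqref{eq:ss} gives $\mathcal E'=-\|w_s\|^2+\langle R,w_s\rangle$. As $\mathcal E(s_0)\le C$ and $\mathcal E\ge-C$,
\begin{equation}\label{eq:weiss}
\int_{s_0}^{s_*}\|w_s\|^2ds\le C .
\end{equation}

Next multiply \eqref{eq:ss} by $w-w_0$. The operator $\mathcal L+1$ is nonpositive in degrees two and higher, and $w\1_{\{w=0\}}=0$. Hence
\begin{equation}\label{eq:var}
\frac12\frac{d}{ds}\|w-w_0\|^2\le\frac12\|w_1\|^2-w_0\,\alpha+Ce^{-s/2}.
\end{equation}
Projecting \eqref{eq:ss} onto degrees $0$ and $1$ gives $(w_0-1)'=(w_0-1)+F_0$ and $w_1'=\frac12w_1+F_1$. By H\"older's inequality, $|F_0|+\|F_1\|\le C(\alpha^{3/4}+e^{-s/2})$. Multiply these equations by $w_0-1$ and $w_1$, which are bounded, and integrate. For every $s<s_*$ we get
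\[
\int_{s_0}^s\left(|w_0-1|^2+\|w_1\|^2\right)\le C+C\int_{s_0}^s\alpha^{3/2}.
\]
Since $-w_0\alpha\le-\alpha+|w_0-1|^2+\alpha^2$, integrating \eqref{eq:var} now gives a constant $C_1$ with
\begin{equation}\label{eq:absorb}
\int_{s_0}^s\alpha\le C_1+C_1\int_{s_0}^s\alpha^{3/2}\qquad\text{for all }s<s_* .
\end{equation}

\smallskip\noindent\textbf{Step 3: Scales at which the contact set is thin.}
Call a radius $r>0$ \emph{flat} if $r\le\delta_0^2$ and $|v_r-p|\le\delta_0$ in $Q_1$, where $p=0$ or $p=p_{e,0}$ for some $e$. We claim that there is $\lambda=\lambda(d)$ with the following property: if
\begin{equation}\label{eq:quiet}
[s-\lambda,s+\lambda]\subset(s_0,s_*)\quad\text{and}\quad\int_{s-\lambda}^{s+\lambda}\|w_s\|^2\le\frac1\lambda,
\end{equation}
then either $e^{-s/2}$ is flat or $\alpha(s)\le(2C_1)^{-2}$.

Suppose not. Take counterexamples $v^j$, $s_j$ with $\lambda_j\to\infty$, and rescale $v^j$ by $e^{-s_j/2}\to0$. By \eqref{eq:growth} and interior estimates, a subsequence converges locally uniformly on $(-\infty,0]\times\R^d$, and weakly in $W^{1,2,p}_{loc}$, to a function $v^\infty\ge0$ of quadratic growth. We have $Hv^\infty=1$ where $v^\infty>0$, and $Hv^\infty=0$ a.e.\ elsewhere. By \eqref{eq:quiet}, $v^\infty$ is homogeneous, so Lemma~\ref{lem:cps} applies. If $v^\infty$ is $0$ or $p_{e,0}$, then $e^{-s_j/2}$ is flat for large $j$. Otherwise $v^\infty(-1,\cdot)>0$ a.e., and then $\alpha(s_j)\to0$. Both cases contradict the choice of the sequence, and the claim follows.

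By \eqref{eq:weiss}, condition \eqref{eq:quiet} fails only on a subset of $(s_0,s_*)$ of measure at most $2\lambda+C\lambda^2$. Let $r_1$ be the largest flat radius in $[r_*,\frac12]$, or $r_1=r_*$ if there is none. Put $s_1=-2\log r_1$. On $(s_0,s_1)$ we have $C_1\alpha^{3/2}\le\alpha/2$ outside a set of bounded measure. So \eqref{eq:absorb} gives $\int_{s_0}^{s_1}\alpha\le C$.

The contact set shrinks as $t$ increases. Therefore, for $r=e^{-s/2}$,
\[
|\{v=0\}\cap Q_r|\le r^2\,|\{x\in B_r:v(-r^2,x)=0\}|\le Cr^{d+2}\alpha(s).
\]
Integrating against $r^{-d-3}dr$ over $(r_1,\frac12)$ gives $\int_{Q_1\setminus Q_{r_1}}\chi^e\,d\nu\le C$.

\smallskip\noindent\textbf{Step 4: The remaining scales.}
If $r_1=r_*$, then $\chi=0$ in $Q_{cr_1}$. If $r_1$ is flat with $p=0$, then $\chi=1$ in $Q_{r_1/2}$. In both cases the proof is complete.

Otherwise $r_1$ is flat with $p=p_{e_0,0}$. Put $R_k=\rho^kr_1$, $\delta_k=2^{-k}\delta_0$ and $b_0=0$. Note that $|f-1|\le\delta_k^2$ in $Q_{R_k}$. Apply Lemma~\ref{lem:flat} repeatedly, up to the first index $N\le\infty$ with $|b_N|>\rho$. This gives
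\[
|v_{R_k}-p_{e_k,b_k}|\le\delta_k\ \text{ in }Q_1\quad(k\le N),\qquad|\rho b_{k+1}-b_k|\le C\delta_k\quad(k<N).
\]
For $k<N$ we thus have $|b_k|\le\rho|b_{k+1}|+C\delta_k$ and $\rho|b_{k+1}|\le C$. Summing gives $\sum_{k<N}|b_k|\le C$.

By \eqref{eq:strip}, $\chi^e=1$ in $Q_{R_k/2}$ outside the strip $|x\cdot e_k|\le(|b_k|+C\sqrt{\delta_k})R_k$. With $R_\infty=0$, it follows that
\[
\int_{Q_{R_0/2}\setminus Q_{R_N/2}}|\chi^e-1|\,d\nu\le C\sum_{k<N}\big(|b_k|+\sqrt{\delta_k}\big)\le C .
\]
Finally, if $N<\infty$, then $|b_N|>\rho$ and \eqref{eq:strip} show that $\chi$ is constant in $Q_{\rho R_N/2}$. We have found the required shells.
\end{proof}

\subsection{Comparison with the tree}\label{sec:end}

We return to $u$ and to the source $\mu$ of Lemma~\ref{lem:source}. For $1\le k\le n$ define
\begin{equation}\label{eq:Z}
\mu_k(x)=\int_{t_{k+1}}^{t_{k+2}}\E\,\mu(s,x+h\eta)\,ds\ge0,\qquad Z_k=\Pi Z_{k-1}+\mu_k,\qquad Z_0=g .
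\end{equation}
The shift in time will allow us to use the Harnack inequality. Let $D_n=1$ if Assumption~\ref{as:finite} holds and $D_n=\log n$ otherwise. Put $\bar m_k=m(4\Lambda t_k,\cdot)$.

\begin{lemma}\label{lem:Z}
For $1\le k\le n$,
\[
|Z_k-u(t_k,\cdot)|\le C\tau\,m(t_k,\cdot)^\eps\,\bar m_k^{1-\eps}+\omega\tau\left(D_n+\bar m_k^{1-\eps}\right).
\]
\end{lemma}

\begin{proof}
Fix $x$ and put $t=t_k$. We compare \eqref{eq:duhamel} with
\[
Z_k(x)=\Pi^kg(x)+\sum_{j=1}^k\int_{t_{j+1}}^{t_{j+2}}\!\!\int q_{k-j}(y)\,\mu(s,x+y)\,dy\,ds .
\]
Lemmas~\ref{lem:european} and \ref{lem:kinks}(iii) bound $\Pi^kg-P_tg$ as required. The terms with $j>k-3$ contribute at most $\omega\tau$, and so do the times $s\notin[t_2,t_{k-1}]$ in \eqref{eq:duhamel}.

In the other terms put $i=k-j\ge3$ and $\theta=t-s\in[t_{i-2},t_{i-1}]$, and apply Lemma~\ref{lem:llt} to $q_i-\Gamma_\theta$. The remainders contribute at most $\omega\tau\sum_{i\le n}(i^{-5/4}+(in)^{-1/2})\le\omega\tau$. The even terms have integral zero, and $1/i\le\tau/\theta$. So, for any bounded measurable function $\beta$, they contribute at most $C\tau I$, where
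\[
I=\int_\tau^t\!\int\left|\mu(t-\theta,x+y)+\mu(t-\theta,x-y)-\beta(\theta)\right|\Gamma_{\Lambda\theta}(y)\,dy\,\frac{d\theta}\theta .
\]
Taking $\beta=0$ gives $I\le\omega\log n$, which settles the general case.

Now let Assumption~\ref{as:finite} hold, and write $G^a=e^{\kappa t}g^a$. Put $r=\sqrt t/\omega_1(x)$, where $\omega_1=C_2e^{C_2|x|}$ and $C_2$ is large. In particular, $r\le\min\{1,\sqrt t/2\}$. Let $Q=Q_r(t,x)$.

We claim that $u$ touches at most one of the functions $G^a$ in $Q$. Suppose that $u=G^a$ at $z\in Q$ and $u=G^{a'}$ at $z'\in Q$. Since $u$ lies above both, $Du(z)=DG^a(z)$ and $Du(z')=DG^{a'}(z')$. In $Q_{\sqrt t}(t,x)$ we have $|u-g(x)|\le\omega\sqrt t$ and $|Hu|\le\omega$. Interior estimates then give $|Du(z)-Du(z')|\le\omega(r/\sqrt t)^{1/2}$. Moreover, each of $g^a$ and $g^{a'}$ agrees with $g$ at a point within $r$ of $x$. Hence, at $x$,
\[
|g^a-g^{a'}|+|Dg^a-Dg^{a'}|\le\omega\,\omega_1^{-1/2},
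\]
with $\omega$ independent of $C_2$. For large $C_2$, Assumption~\ref{as:finite} forces $a=a'$.

We will take $|\beta|\le\omega(x)$, with $\beta=0$ for $\theta\ge r^2$. The region $\theta\ge r^2$ then contributes at most $\omega\log(t/r^2)\le\omega$ to $I$. The region $\theta<r^2$, $|y|\ge r$ contributes at most $\omega\int_0^{r^2}e^{-cr^2/\theta}d\theta/\theta\le\omega$. The remaining region corresponds to $Q$. If $Q\cap\mathcal S$ is empty, it contributes nothing when $\beta=0$.

Otherwise $Q\cap\mathcal S=Q\cap\{u=G^a\}$ for a single $a$. The function $v=u-G^a\ge0$ then satisfies, a.e.\ in $Q$,
\[
Hv=f\1_{\{v>0\}},\qquad\mu=f\1_{\{v=0\}},\qquad\text{where }f=-HG^a .
\]
There, $f$ and its parabolic Lipschitz constant are bounded by some $F=\omega(x)\ge1$.

To bound $v$, pick $(s_0,y_0)\in Q\cap\mathcal S$, and let $\ell$ be the tangent plane of $g^a+\Phi$ at $y_0$. Then $\ell\le g^a+\Phi\le\psi$, with equality at $y_0$. For $(s,y)\in Q$, formula \eqref{eq:duhamel} and Lemma~\ref{lem:kinks}(ii) give
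\[
v(s,y)\le P_s(\psi-\ell)(y)+\omega t\le Ct\,m(2t,y_0)+\omega t\le\omega t\,(1+\bar m_k(x)).
\]
In view of \eqref{eq:monotone}, Theorem~\ref{thm:dini} applies to $v(t+r^2\cdot,x+r\cdot)/(Fr^2)$, with $M=\omega(1+\bar m_k(x))$. Since $\Gamma_{\Lambda\theta}(y)/\theta\le C|(\theta,y)|^{-d-2}$, it provides $\beta$ for which the last region contributes at most $CF\log M$. Thus $I\le\omega(1+\bar m_k^{1-\eps})$.
\end{proof}

The first term in Lemma~\ref{lem:Z} is large near a kink. The next lemma shows that it can be ignored when $Z_k$ is compared with the obstacle.

\begin{lemma}\label{lem:almost}
There is a choice of $\omega$ such that $\mathcal R_k=\omega(D_n+\bar m_k^{1-\eps})$ satisfies, for $1\le k\le n$,
\[
Z_k\ge G(t_k,\cdot)-\tau\mathcal R_k\ \text{ everywhere},\qquad Z_k\le G(t_k,\cdot)+\tau\mathcal R_k\ \text{ where }\mu_k>0 .
\]
\end{lemma}

\begin{proof}
Fix $x$, and write $\bar m=\bar m_k(x)$ and $w=(u-G)(t_k,x)\ge0$.

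Jensen's inequality for $\psi$ and Taylor's formula for $\Phi$ give $Z_k\ge\Pi^kg\ge G(t_k,\cdot)-\omega k\tau$. This proves the first bound if $k\le\bar m^{1-\eps}$. If $k>\bar m^{1-\eps}$, then $\bar m\,k^{-\eps/(1-\eps)}\le\bar m^{1-\eps}$. Lemma~\ref{lem:kinks}(i) and Young's inequality then give
\[
C\tau\,m(t_k,x)^\eps\bar m^{1-\eps}\le\omega\tau\bar m^{1-\eps}+Cw^\eps\big(\tau\bar m\,k^{-\eps/(1-\eps)}\big)^{1-\eps}\le w+\omega\tau\bar m^{1-\eps}.
\]
So Lemma~\ref{lem:Z} gives $Z_k\ge u-w-\tau\mathcal R_k$ at $x$, which is the first bound.

Suppose that $\mu_k(x)>0$. Then $\mathcal S$ contains a point $(s,y)$ with $t_{k+1}\le s\le t_{k+2}$ and $|y-x|\le Ch$. The function $u-e^{\kappa t}(\ell_y-\Phi)$ is at least $u-G\ge0$, vanishes at $(s,y)$, and has heat operator bounded by $\omega$. The Harnack inequality in $(t_{k-1},s]\times B_{2Ch}(y)$ gives $w\le\omega\tau$. Hence $m(t_k,x)\le\omega$ by Lemma~\ref{lem:kinks}(i), and Lemma~\ref{lem:Z} gives the second bound.
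\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\mathcal R_0=0$. We first show that every stopping time $\sigma\le n$ of the walk satisfies
\begin{equation}\label{eq:stopped}
\E\,\mathcal R_{n-\sigma}(x+S_\sigma)\le\omega(x)D_n .
\end{equation}
By Chebyshev's inequality there is $R$ such that $q_k$ gives mass at least $\frac12$ to $B_{R\sqrt{t_k}}$ for $1\le k\le n$. For $y$ in that ball, Lemma~\ref{lem:kinks}(ii) gives $\bar m_k(x)\le Cm^*(x+y)$. So there is a function $J=\omega(D_n+(m^*)^{1-\eps})$ with
\[
\mathcal R_k(x)\le J_k(x):=\int q_k(y)J(x+y)\,dy\qquad(0\le k\le n).
\]
The process $J_{n-j}(x+S_j)$ is a martingale. Its initial value is at most $CP_{\Lambda T}J(x)$, which is at most $\omega D_n$ by Lemma~\ref{lem:kinks}(iv). This proves \eqref{eq:stopped}.

By \eqref{eq:Z}, $Z_{n-j}(x+S_j)$ is a supermartingale. The first bound of Lemma~\ref{lem:almost} and \eqref{eq:stopped} give $U_n(x)\le Z_n(x)+\omega\tau D_n$.

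Conversely, let $\sigma$ be the first $j<n$ with $\mu_{n-j}(x+S_j)>0$, or $\sigma=n$ if there is none. Up to $\sigma$ the process is a martingale. The second bound of Lemma~\ref{lem:almost} and \eqref{eq:stopped} give
\[
Z_n(x)=\E Z_{n-\sigma}(x+S_\sigma)\le U_n(x)+\omega\tau D_n .
\]
Finally, $m(T,\cdot)+\bar m_n\le\omega$, so Lemma~\ref{lem:Z} gives $|Z_n-u(T,\cdot)|\le\omega\tau D_n$. Therefore $|U_n-u(T,\cdot)|\le\omega\tau D_n$, which proves \eqref{eq:log} and \eqref{eq:sharp}.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

We construct a superharmonic $g$, so that $V=g$. Where $g$ is harmonic, the walk can still profit from its fourth derivatives. We arrange a profit of order $\tau/j$ at the $j$-th of infinitely many scales. The corresponding changes in $D^2g$ are nearly orthogonal and square summable. Each scale is screened by many small copies of the next one, as in the ``crushed ice'' problem of \citet{RT}.

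\smallskip\noindent\textbf{Step 1: The building block.}
Identify $\R^2$ with $\mathbb C$, and let $\partial=\frac12(\partial_1-i\partial_2)$. If $g$ is harmonic near a point, Taylor's formula gives
\begin{equation}\label{eq:consist}
\Pi g-g=\tfrac{\tau^2}{6}(g_{1111}+6g_{1122}+g_{2222})+O(\tau^3)=\tfrac{\tau^2}3\Theta g+O(\tau^3),\qquad\Theta g:=-4\re\partial^4g .
\end{equation}
The map $z=\zeta+\frac14\zeta^{-3}$ sends $\{|\zeta|>1\}$ conformally onto the complement of a compact set $D$ with smooth boundary, and $B_{3/4}\subset D\subset\bar B_{5/4}$. Let $\phi$ be a smooth radial superharmonic function equal to $-\log|z|$ for $|z|\ge\frac14$. Outside $D$ define
\[
W=\tfrac14+\re\frac{\bar z-\zeta^{-1}-\frac14\zeta^3}{z^3}.
\]
Then $W=\frac14$ on $\partial D$. Outside $D$ we have $|W|\le C|z|^{-2}$ and $\Delta W=-12\re z^{-4}=\Theta\phi$. Also $|D^2\phi|\le C\min\{1,|z|^{-2}\}$.

\smallskip\noindent\textbf{Step 2: The construction.}
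Fix a small $\vartheta>0$ and a large $M$, to be chosen in Step 3, and put $\vartheta_j=4^{-j}\vartheta$. Let $E_0=D$, $N_0=\emptyset$, and $x_0\in\partial D$. Suppose that $E_k$, $N_k$ and $g_k$ have been defined for $1\le k<j$. Put
\[
F_{j-1}=\sum_{k<j}\partial^2g_k,\qquad A_j=1+\sum_{k<j}\left(\|D^3g_k\|_\infty^2+\|D^4g_k\|_\infty\right).
\]
For small $\lambda_j$ and $s_j$, let $\mathcal C_j$ be a maximal $s_j$-separated subset of $\{z\in E_{j-1}:\operatorname{dist}(z,\partial E_{j-1})=s_j\}$, and put $r_j=\lambda_js_j$. Call $c\in\mathcal C_j$ \emph{active} if $|F_{j-1}(c)|\le M$. Define
\begin{align*}
E_j&=\bigcup_{c\in\mathcal C_j}(c+r_jD),&N_j&=\bigcup_{c\in\mathcal C_j}\bar B_{r_j/2}(c),\\
g_j&=\frac{r_j^2}j\sum_{c\text{ active}}\phi\Big(\frac{\cdot-c}{r_j}\Big),&W_j&=\frac1j\sum_{c\text{ active}}W\Big(\frac{\cdot-c}{r_j}\Big).
\end{align*}
Then $\Delta W_j=\Theta g_j$ outside $E_j$. We choose first $\lambda_j\le\frac14$ and then $s_j$ so small that the following hold.
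\begin{enumerate}
\item[(a)] For every $z$, the sum of $r_j^2|z-c|^{-2}$ over the centers $c\in\mathcal C_j$ with $|z-c|\ge s_j/2$ is at most $\vartheta_j$.
\item[(b)] $E_j\subset\operatorname{int}E_{j-1}\setminus N_{j-1}$, $|g_j|\le2^{-j}$ on $B_j$, and $F_{j-1}$ oscillates by at most $1$ on discs of radius $s_j$.
\item[(c)] From any starting point on $\partial E_{j-1}$, the time $\sigma$ at which $X$ hits $E_j$ satisfies $\E(\sigma\wedge1)\le\vartheta_j/A_j$, and $X$ meets $N_1\cup\dots\cup N_{j-1}$ before $\sigma$ with probability at most $\vartheta_j$.
\end{enumerate}

These choices are possible. The boundary $\partial E_{j-1}$ is a finite union of smooth curves. So a disc of radius $ks_j$ contains $O(k)$ centers, uniformly for small $s_j$, and the sum in (a) is $O(\lambda_j^2)$. There are $O(1/s_j)$ centers in all, so (b) holds for small $s_j$.

For (c), note that every point of $\partial E_{j-1}$ is within $2s_j$ of a center. From such a point, $X$ hits $E_j$ before moving a distance $10s_j$ with probability at least $c(\lambda_j)>0$. If it fails, it returns to $\partial E_{j-1}$ and tries again. The duration of an attempt, return included, tends to $0$ in probability as $s_j\to0$, uniformly in the starting point. Hence so does $\sigma$. Since $N_1,\dots,N_{j-1}$ lie at a positive distance from $\partial E_{j-1}$, (c) follows.

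At most one center lies at distance less than $s_j/2$ from any given point. So (a) gives, with an absolute constant $C$,
\begin{equation}\label{eq:small}
|\partial^2g_j|,|W_j|\le\frac Cj,\qquad|\partial^2g_j|,|W_j|\le\frac{C\vartheta_j}j\ \text{ at distance at least $s_j/2$ from the active centers},
\end{equation}
wherever these functions are defined. The second bound applies in particular outside $\operatorname{int}E_{j-1}$.

Let $g=\sum_jg_j$. The series converges locally uniformly, and $g$ is superharmonic. The discs that form the sets $N_j$ are pairwise disjoint, so $|\Delta g|\le C$. Given $z$ and $J$, let $j\le J$ be the last generation with an active center within $s_j/2$ of $z$. Then $|F_{j-1}(z)|\le M+1$ by (b), and \eqref{eq:small} gives $|F_J(z)|\le M+C$. If there is no such $j$, then $|F_J(z)|\le C$. Hence $D^2g$ is bounded.

Up to a constant, $g$ is the logarithmic potential of a bounded density with compact support. So $Dg$ is bounded too. Since $g(X)$ is a supermartingale, $V=g$.

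\smallskip\noindent\textbf{Step 3: The profit from each generation.}
Start $X$ at $x_0$, and let $\sigma_j$ be its hitting time of $E_j$. Fix $J$. Let $O$ be the complement of $E_J\cup N_1\cup\dots\cup N_{J-1}$, and let $\varsigma$ be the exit time from $O$, capped at $1$. Put $T_j=\sigma_j\wedge\varsigma$. By (c) and the strong Markov property, for $j\le J$,
\begin{equation}\label{eq:times}
\PP(\sigma_j>\varsigma)\le\vartheta,\qquad\E(\varsigma-T_j)\le4^{-j}/A_{j+1}.
\end{equation}

For $k<j\le J$, the process $\mathcal M^k_t=\partial^2g_k(X_{t\wedge\varsigma})$ is a bounded martingale. Write
\[
F_{j-1}(X_{T_j})=\sum_{k<j}\left[\mathcal M^k_{T_{k-1}}+\big(\mathcal M^k_{T_k}-\mathcal M^k_{T_{k-1}}\big)+\big(\mathcal M^k_{T_j}-\mathcal M^k_{T_k}\big)\right].
\]
The first terms are bounded by $C\vartheta_k$, by \eqref{eq:small}. The second terms are orthogonal and bounded by $C/k$. The third terms have $L^2$ norm at most $C2^{-k}$, by It\^o's isometry and \eqref{eq:times}. So $\E|F_{j-1}(X_{T_j})|^2\le C$, with $C$ absolute. By (b), the probability that $X_{T_j}$ lies on a component of $E_j$ with an inactive center is therefore at most $C(M-1)^{-2}$.

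On the boundary of a component with an active center, $jW_j\ge\frac14-C\vartheta_j$. Dynkin's formula, \eqref{eq:small} and \eqref{eq:times} now give
\[
\E\int_0^{T_j}\Theta g_j(X_t)\,dt=\E W_j(X_{T_j})-W_j(x_0)\ge\frac1j\left(\frac14-C\vartheta-\frac C{(M-1)^2}\right)\ge\frac1{8j},
\]
for suitable absolute constants $\vartheta$ and $M$. By \eqref{eq:times}, extending the integral from $T_j$ to $\varsigma$ changes it by at most $C4^{-j}$. For $j>J$, Dynkin's formula and \eqref{eq:small} give $|\E\int_0^\varsigma\Theta g_j(X_t)\,dt|\le C\vartheta_j$.

The support of $\Delta g$ lies at a positive distance from $O$. So $\sum_j\Theta g_j$ converges uniformly on $O$, and
\begin{equation}\label{eq:profit}
\E\int_0^\varsigma\Theta g(X_t)\,dt\ge\sum_{j\le J}\frac1{8j}-C .
\end{equation}

\smallskip\noindent\textbf{Step 4: Conclusion.}
Stop the walk $x_0+S_k$ at its exit time $\varsigma_n$ from $O$, capped at $n$. For fixed $J$, the expansion \eqref{eq:consist} holds uniformly on $O$. Hence
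\[
n\left(V_n(x_0)-g(x_0)\right)\ge\frac13\,\E\sum_{k<\varsigma_n}\tau\,\Theta g(x_0+S_k)+O(\tau).
\]
The function $\Theta g$ is bounded and continuous on $\bar O$. Since $\partial O$ is smooth, the exit time is almost surely a continuous functional of the Brownian path. By Donsker's theorem, the right-hand side converges to one third of the left-hand side of \eqref{eq:profit}. As $J$ is arbitrary, $n(V_n(x_0)-V(x_0))\to+\infty$.

A function $g$ is convex in $(e^{x_1},e^{x_2})$ exactly when $D^2g-\operatorname{diag}(Dg)\ge0$. This holds after subtracting a large multiple of $x_1+x_2$. The subtraction does not change $V_n-V$, because $X$ and the walk are martingales. \qed

\begin{thebibliography}{99}\small
\bibitem[Amin and Khanna(1994)]{AK} K. Amin and A. Khanna. Convergence of American option values from discrete- to continuous-time financial models. \emph{Math. Finance} 4, 1994.
\bibitem[Andersson et~al.(2013)]{ALS} J. Andersson, E. Lindgren and H. Shahgholian. Optimal regularity for the no-sign obstacle problem. \emph{Comm. Pure Appl. Math.} 66, 2013.
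\bibitem[Baiocchi(1977)]{Bai} C. Baiocchi. Estimations d'erreur dans $L^\infty$ pour les in\'equations \`a obstacle. In \emph{Lecture Notes in Math.} 606, 1977.
\bibitem[Blanchet(2006)]{Bla} A. Blanchet. On the singular set of the parabolic obstacle problem. \emph{J. Differential Equations} 231, 2006.
\bibitem[Boyle et~al.(1989)]{BEG} P. Boyle, J. Evnine and S. Gibbs. Numerical evaluation of multivariate contingent claims. \emph{Rev. Financ. Stud.} 2, 1989.
\bibitem[Broadie and Detemple(1997)]{BD} M. Broadie and J. Detemple. The valuation of American options on multiple assets. \emph{Math. Finance} 7, 1997.
\bibitem[Caffarelli(1977)]{Caf} L. Caffarelli. The regularity of free boundaries in higher dimensions. \emph{Acta Math.} 139, 1977.
\bibitem[Caffarelli et~al.(2004)]{CPS} L. Caffarelli, A. Petrosyan and H. Shahgholian. Regularity of a free boundary in parabolic potential theory. \emph{J. Amer. Math. Soc.} 17, 2004.
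\bibitem[Cox et~al.(1979)]{CRR} J. Cox, S. Ross and M. Rubinstein. Option pricing: a simplified approach. \emph{J. Financ. Econ.} 7, 1979.
\bibitem[De~Silva(2011)]{DeS} D. De Silva. Free boundary regularity for a problem with right hand side. \emph{Interfaces Free Bound.} 13, 2011.
\bibitem[Dolinsky(2010)]{Dol} Y. Dolinsky. Error estimates for multinomial approximations of American options in Merton's model. arXiv:1004.1575, 2010.
\bibitem[Durandard and Strulovici(2024)]{DS} T. Durandard and B. Strulovici. Existence, uniqueness, and regularity of solutions to nonlinear and non-smooth parabolic obstacle problems. arXiv preprint, 2024.
\bibitem[Jaillet et~al.(1990)]{JLL} P. Jaillet, D. Lamberton and B. Lapeyre. Variational inequalities and the pricing of American options. \emph{Acta Appl. Math.} 21, 1990.
\bibitem[Jakobsen(2003)]{Jak} E. Jakobsen. On the rate of convergence of approximation schemes for Bellman equations associated with optimal stopping time problems. \emph{Math. Models Methods Appl. Sci.} 13, 2003.
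\bibitem[Lamberton(1998)]{L98} D. Lamberton. Error estimates for the binomial approximation of American put options. \emph{Ann. Appl. Probab.} 8, 1998.
\bibitem[Lamberton(2002)]{L02} D. Lamberton. Brownian optimal stopping and random walks. \emph{Appl. Math. Optim.} 45, 2002.
\bibitem[Lamberton(2020)]{L20} D. Lamberton. On the binomial approximation of the American put. \emph{Appl. Math. Optim.} 82, 2020. arXiv:1802.05614.
\bibitem[Lewy and Stampacchia(1970)]{LS} H. Lewy and G. Stampacchia. On the smoothness of superharmonics which solve a minimum problem. \emph{J. Analyse Math.} 23, 1970.
\bibitem[Lieberman(1996)]{Lie} G. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.
\bibitem[Lindgren and Monneau(2015)]{LM} E. Lindgren and R. Monneau. Pointwise regularity of the free boundary for the parabolic obstacle problem. \emph{Calc. Var. Partial Differential Equations} 54, 2015.
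\bibitem[Mart\'inez and Ros-Oton(2026)]{MR} A. Mart\'inez and X. Ros-Oton. Dimension of the singular set in the parabolic obstacle problem. arXiv:2603.06352, 2026.
\bibitem[Mateu et~al.(2009)]{MOV} J. Mateu, J. Orobitg and J. Verdera. Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings. \emph{J. Math. Pures Appl.} 91, 2009.
\bibitem[Monneau(2003)]{Mon} R. Monneau. On the number of singularities for the obstacle problem in two dimensions. \emph{J. Geom. Anal.} 13, 2003.
\bibitem[Nitsche(1977)]{Nit} J. Nitsche. $L_\infty$-convergence of finite element approximations. In \emph{Lecture Notes in Math.} 606, 1977.
\bibitem[Peskir and Shiryaev(2006)]{PS} G. Peskir and A. Shiryaev. \emph{Optimal Stopping and Free-Boundary Problems}. Birkh\"auser, 2006.
\bibitem[Rauch and Taylor(1975)]{RT} J. Rauch and M. Taylor. Potential and scattering theory on wildly perturbed domains. \emph{J. Funct. Anal.} 18, 1975.
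\bibitem[\v{S}i\v{s}ka(2011)]{Sis} D. \v{S}i\v{s}ka. Error estimates for finite difference approximations of American put option price. arXiv:1109.4032, 2011.
\bibitem[Villeneuve(1999)]{Vil} S. Villeneuve. Exercise regions of American options on several assets. \emph{Finance Stoch.} 3, 1999.
\bibitem[Walsh(2003)]{Walsh} J. Walsh. The rate of convergence of the binomial tree scheme. \emph{Finance Stoch.} 7, 2003.
\bibitem[Weiss(1999)]{Weiss} G. Weiss. Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems. \emph{SIAM J. Math. Anal.} 30, 1999.
\end{thebibliography}

\end{document}
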